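# Approximating the Chromatic Number of $(k+1)$-Claw-Free Graphs: the Threshold is $k/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimum colouring of $(k+1)$-claw-free graphs, a problem that contains edge colouring of hypergraphs of rank $k$. Greedy colouring has ratio $k$. We give an algorithm with ratio $(\frac14+\epsilon)k+O_\epsilon(1)$, and we show that the constant $\frac14$ is optimal for $(k+1)$-claw-free graphs unless $\mathrm{NP}\subseteq\mathrm{BPP}$. More generally, the algorithm colours any graph of maximum degree $\Delta$ and chromatic number $\chi$ with $(\frac14+\epsilon)\Delta+O_\epsilon(\chi)$ colours. It is a semi-random process that decomposes a fractional solution into independent sets inside each neighbourhood, and colours these sets together.

## 1. Introduction

A graph is *$(k+1)$-claw-free* if no neighbourhood contains $k+1$ pairwise non-adjacent vertices. The standard example is the intersection graph of a family of sets of size at most $k$. Finding a largest independent set of that graph is $k$-set packing. Colouring it is edge colouring of a hypergraph of rank $k$, or equivalently, scheduling unit jobs that each need at most $k$ specified resources.

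The packing problem was settled recently. Hajiaghayi and Mittal [5] and Hu et al. [7] obtained the ratio $(\frac14+o(1))k$, also for $(k+1)$-claw-free graphs, where it matches the hardness results of [10, 12]. This does not settle colouring. The usual analysis of repeatedly removing a large independent set loses a logarithmic factor, which is worse than greedy.

A $(k+1)$-claw-free graph has $\Delta\le k(\chi-1)$, so greedy colouring has ratio $k$. The only improvements of the leading constant that we know of come from bounds of the form $\chi\le\lceil(1-\gamma)(\Delta+1)+\gamma\omega\rceil$, where $\omega$ is the clique number. These were introduced by Reed [17]. Hurley et al. [8] obtain $\gamma=0.119$ for large $\Delta$, and a recent preprint [19] obtains $\gamma=\frac14$. Such a bound determines $\chi$ within a factor of about $(1-\gamma)k$. Even Reed's conjectured value $\gamma=\frac12$, which would be best possible, gives only $k/2$. For hypergraphs with restricted intersections, see [4].

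We prove the following, for every constant $\epsilon>0$.

- Every graph can be coloured with $(\frac14+\epsilon)\Delta+O_\epsilon(\chi)$ colours in expected polynomial time (Theorem 5.1 and Corollary 5.2).
- This gives the ratio $(\frac14+\epsilon)k+O_\epsilon(1)$ for colouring $(k+1)$-claw-free graphs and for edge colouring hypergraphs of rank $k$. Here $k$ may be part of the input, and the ratio holds against a constant level of the Lasserre system.
- For all large $k$, the ratio $(\frac14-\epsilon)k$ is impossible for $(k+1)$-claw-free graphs unless $\mathrm{NP}\subseteq\mathrm{BPP}$ (Theorem 6.3). We do not prove this lower bound for the special case of hypergraphs.

The constant $\frac14$ has the same origin as in [5, 7]: independent vertices in one neighbourhood can share the cost of blocking their common neighbours. Those algorithms control one global potential, whereas colouring needs progress at every vertex. Our main lemma gives explicit sampling rates for which the required inequality holds at each vertex separately. We use these rates in a weighted semi-random process in the style of Johansson and Kahn; see [14].

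## 2. Preliminaries and notation

Let $G$ be a graph with maximum degree $\Delta\ge1$. We write $N(v)$ for the set of neighbours of $v$. For a vector $y$ on the vertices, let $y(S)=\sum_{v\in S}y_v$.

For $t\ge2$, let $\beta_t=\beta_t(G)$ be the largest size of a vertex set that contains no independent set of size $t$. Clearly, $\beta_t\ge1$.

**2.1. Probabilistic tools.** We use two standard results.

*McDiarmid's inequality* (see [14]). Suppose that a function of $m$ independent random variables changes by at most $c$ when one variable is changed. Then it exceeds its mean by $s$ or more with probability at most $\exp(-2s^2/(mc^2))$.

*The Moser–Tardos theorem* [15]. Consider events determined by independent variables. Suppose that each has probability at most $p$ and shares variables with at most $g$ others, where $ep(g+1)\le1$. Then an outcome avoiding all the events can be found with an expected polynomial number of resamplings.

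**2.2. Constants.** Fix a rational $\epsilon\in(0,\frac14]$, and let $\theta=1/(\frac14+\epsilon)$. Choose a rational $\eta\in(0,1)$ so small that
$$\frac{(1-\eta)^2}{\theta+2\eta}\ \ge\ \frac14+4\eta. \tag{1}$$
Then $\eta\le\epsilon/4$ and $\theta+2\eta<4$. Let $C=4/\eta$ and $B=C/\eta$. Choose integers $\ell,t,h,Y$ with
$$\ell\ge\frac{24C}{\eta^2},\qquad t\ge\frac{3\cdot2^\ell C^2}{\eta^3},\qquad e^{-h/4}\le\eta,\qquad Y\ge4e^{2hB}.$$
Let $\tau$ be the reciprocal of an integer, with $2\tau B^2\le\eta$. Put $I=h/\tau$ and $\xi=\eta/((C+1)I)$.

Finally, let $K\ge3CY/\eta^3$ be an integer that is sufficiently large in terms of all these constants. Every constant here, and every implicit constant in Sections 4 and 5, depends only on $\epsilon$.

## 3. Relaxation and lower bounds

Suppose that $G$ is $(k+1)$-claw-free. The incidence vectors of its independent sets satisfy
$$(LP)\qquad x_u+x_v\le1\quad\forall\, uv\in E(G),\qquad x(N(v))\le k\quad\forall\, v,\qquad 0\le x\le1.$$
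Let $\chi^*$ be the least $z>0$ such that the vector with all entries $1/z$ is feasible for level $t$ of the Lasserre system applied to $(LP)$. Averaging the classes of an optimal colouring shows that $\chi^*\le\chi$.

We need the decomposition theorem of Karlin, Mathieu and Nguyen [9], in the form given by Rothvoß [18].

**Theorem 3.1.** *Suppose that every feasible solution of $(LP)$ has at most $t-1$ entries equal to one in a set $S$. Then every vector feasible for level $t$ is a convex combination of feasible solutions of $(LP)$ that are integral on $S$.*

The last step of the next proof extends the argument of Cheriyan and Gao for cliques [1, Lemma 4.3].

**Lemma 3.2.** *Every graph has $\beta_t\le(t-1)\chi$. If $G$ is $(k+1)$-claw-free, then $\Delta\le k\chi^*$ and $\beta_t\le(t-1)\chi^*$.*

*Proof.* Let $S$ contain no independent set of size $t$. Each colour class meets $S$ in at most $t-1$ vertices, which gives the first claim. The constraints $x(N(v))\le k$ give the second.

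The entries equal to one in a solution of $(LP)$ form an independent set. Hence Theorem 3.1 applies to $S$, and it gives $|S|/\chi^*\le t-1$. ∎

## 4. Clusters and their properties

In this section we assume that $\Delta\ge K\beta_t$.

**Lemma 4.1.** *In polynomial time, any vector $x\ge0$ on the vertices can be written as $x=\sum_Q\lambda_Q\mathbf 1_Q+x'$. Here the sets $Q$ are independent sets of size $t$, each $\lambda_Q$ is positive, and the remainder $x'\ge0$ has at most $\beta_t$ nonzero entries.*

*Proof.* While the support of $x$ contains an independent set $Q$ of size $t$, subtract $(\min_{v\in Q}x_v)\mathbf 1_Q$ from $x$. Each step shrinks the support. ∎

Let $y\ge0$ be a vector on the vertices. Define the *load* and the *rate* of a vertex $v$ by
$$d_v=y(N(v)),\qquad \rho_v=\frac{y_v}{d_v+\eta}.$$
We call $y$ *admissible* if $y_v\le Y/\Delta$ and $d_v\le C$ for every $v$ in its support. In that case $\rho(N(v))\le d_v/\eta\le B$ for every $v$ in the support.

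A *cluster system* is a list of independent sets $T$, called *clusters*, with rates $r_T\ge0$. Each cluster is a single vertex or is contained in a neighbourhood. Let $\kappa(a,b)$ denote the total rate of the clusters that meet both $N(a)$ and $N(b)$.

**Lemma 4.2.** *Given an admissible $y$, we can compute in polynomial time a cluster system within the support of $y$ such that*

(i) *$\sum_{T\ni v}r_T=\rho_v$ for every vertex $v$;*

(ii) *$\sum_{b\in N(a)}y_b\,\kappa(a,b)\le(\frac14+\eta)\,d_a$ for every $a$ in the support of $y$.*

*Proof.* For each $u$ in the support, define a vector $x^u$ on $N(u)$ by
$$x^u_v=\rho_v\,\frac{y_u}{d_v+\eta}\ \le\ \frac{y_uy_v}{\eta^2}.$$
Apply Lemma 4.1 to $x^u$. This writes $x^u$ as a nonnegative combination of independent $t$-sets and at most $\beta_t\le\Delta/K$ singletons. We call these sets *pieces with centre $u$*.

For each $v$ in the support, add a piece $\{v\}$ with no centre and with coefficient $\rho_v\eta/(d_v+\eta)$. The coefficients of the pieces containing $v$ now sum to $\rho_v$.

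Each singleton piece becomes a cluster whose rate is its coefficient. Each piece $Q$ of size $t$ is thinned as follows. For $p\in\{1,\frac12,\dots,2^{1-\ell}\}$, let $Q_p$ be the random subset that keeps each vertex of $Q$ independently with probability $p$. For every such $p$ and every nonempty $T\subseteq Q$, create a cluster $T$ of rate
$$\frac{\lambda_Q}{\ell p}\,\Pr[Q_p=T].$$
Each vertex of $Q$ receives total rate $\lambda_Q$ from these clusters. This proves (i).

For (ii), fix $a$ and $b$ in the support. We split $\kappa(a,b)$ into three contributions.

**Case a.** *Pieces of size $t$ with centre in $N(a)$.* Their coefficients sum to at most
$$\frac1t\sum_{u\in N(a)}\frac{y_ud_u}{\eta^2}\le\frac{C^2}{t\eta^2}.$$
The clusters made from $Q$ have total rate at most $2^\ell\lambda_Q$. So the contribution is at most $\eta/3$.

**Case b.** *Singleton pieces with centre in $N(a)$.* Their coefficients sum to at most
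$$\sum_{u\in N(a)}\frac\Delta K\cdot\frac{y_uY}{\eta^2\Delta}\le\frac{CY}{\eta^2K}\le\frac\eta3.$$

**Case c.** *All other pieces.* For a piece $Q$, let
$$n_{ab}=|Q\cap N(a)\cap N(b)|,\qquad n=|Q\cap N(a)|+|Q\cap N(b)|.$$
A singleton contributes $n_{ab}$ times its coefficient. Now let $|Q|=t$. We may assume that $n>0$, since otherwise $Q$ contributes nothing.

If $Q_p$ meets both neighbourhoods, then it contains a common neighbour, or two distinct vertices, one in each neighbourhood. This has probability at most $pn_{ab}+\min(1,p^2n^2)$. Hence $Q$ contributes at most
$$\lambda_Q\Big(n_{ab}+\frac n\ell\sum_p\min\Big(\frac1{pn},\,pn\Big)\Big)\le\lambda_Q\Big(n_{ab}+\frac{4n}\ell\Big),$$
because the sum splits into two geometric series, each at most 2. Over all pieces, the terms $4n\lambda_Q/\ell$ add up to at most
$$\frac4\ell\big(\rho(N(a))+\rho(N(b))\big)\le\frac{8B}\ell\le\frac\eta3.$$

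Let $s_v=y(N(a)\cap N(v))$. The pieces of Case c that contain $v$ have total coefficient
$$\rho_v-\sum_{u\in N(a)\cap N(v)}x^u_v=\rho_v\Big(1-\frac{s_v}{d_v+\eta}\Big).$$
The three cases together give
$$\kappa(a,b)\le\eta+\sum_{v\in N(a)\cap N(b)}\rho_v\Big(1-\frac{s_v}{d_v+\eta}\Big).$$
Multiply by $y_b$ and sum over $b\in N(a)$. Using $s(1-s/z)\le z/4$, we get
$$\sum_{b\in N(a)}y_b\,\kappa(a,b)\le\eta d_a+\sum_{v\in N(a)}\rho_v\,s_v\Big(1-\frac{s_v}{d_v+\eta}\Big)\le\eta d_a+\sum_{v\in N(a)}\frac{y_v}4.$$
This is (ii). ∎

## 5. Algorithm, masses and energies

We now state and prove the upper bound.

**Theorem 5.1.** *With $\epsilon$, $t$ and $K$ as in Section 2.2, there is a randomized algorithm with expected polynomial running time that colours every graph with at most $(\frac14+2\epsilon)\Delta+K\beta_t$ colours.*

Lemma 3.2 and a rescaling of $\epsilon$ give the following.

**Corollary 5.2.** *For every constant $\epsilon>0$, in expected polynomial time we can colour*

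- *any graph with $(\frac14+\epsilon)\Delta+O_\epsilon(\chi)$ colours, and*
- *any $(k+1)$-claw-free graph with $\big((\frac14+\epsilon)k+O_\epsilon(1)\big)\chi^*$ colours.*

*In particular, the ratio $(\frac14+\epsilon)k+O_\epsilon(1)$ holds for edge colouring hypergraphs of rank $k$.*

If $\Delta<K\beta_t$, then greedy colouring uses at most $\Delta+1\le K\beta_t$ colours. So we assume that $\Delta\ge K\beta_t$.

The algorithm need not know $\beta_t$. We use the assumption only through two facts: $\Delta\ge K$, and every remainder produced by Lemma 4.1 has at most $\Delta/K$ nonzero entries. If either fact fails, then $\Delta<K\beta_t$, and the algorithm returns a greedy colouring.

We work with $m=\lceil(\frac14+\epsilon)\Delta\rceil\le\Delta$ colours. The algorithm keeps a proper partial colouring, the set $U$ of uncoloured vertices, and a vector $y^c\ge0$ for each colour $c$. Let $d^c$ and $\rho^c$ be the loads and rates of $y^c$. For $v\in U$, define the *mass*, the *energy* and the *relative degree* by
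$$M_v=\sum_cy^c_v,\qquad D_v=\sum_cy^c_v\,d^c_v,\qquad Z_v=\frac{|N(v)\cap U|}\Delta.$$

**5.1. One round.** For each colour $c$, apply Lemma 4.2 to $y^c$. Activate each cluster $T$ of each colour independently with probability $\tau r_T$.

A vertex $v$ is *free* for $c$ if no active cluster of colour $c$ meets $N(v)$. It *wins* $c$ if it is free for $c$ and lies in an active cluster of colour $c$. Two adjacent vertices cannot win the same colour.

For $v$ in the support of $y^c$, let $\pi^c_v$ be the probability that $v$ is free for $c$. Then
$$\pi^c_v\ge1-\tau B\ge e^{-2\tau B}. \tag{2}$$
Put $\hat y^c_v=y^c_v/\pi^c_v$ if $v$ is in the support and is free for $c$. Otherwise put $\hat y^c_v=0$.

Let $\hat U$ be the set of vertices of $U$ that win no colour. For every $a\in U$, define
$$\hat M_a=\sum_c\hat y^c_a,\qquad \hat D_a=\sum_c\sum_{b\in N(a)\cap\hat U}\hat y^c_a\,\hat y^c_b,\qquad \hat Z_a=\frac{|N(a)\cap\hat U|}\Delta.$$
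We call the outcome *good* if every $a\in U$ satisfies
$$\hat M_a\ge M_a-\xi,\qquad \hat D_a\le D_a+\xi,\qquad \hat Z_a\le e^{-\tau/4}Z_a+\xi. \tag{3}$$

**5.2. Main algorithm.**

> Set $U:=V(G)$, and set $y^c_v:=1/m$ for all $v$ and $c$.
>
> **Repeat** $I$ times:
> 1. Compute the cluster systems and find a good outcome.
> 2. Give each vertex of $U\setminus\hat U$ one of the colours it wins. Set $U:=\hat U$.
> 3. For each $c$, set $y^c:=\hat y^c$ on $U$ and $y^c:=0$ elsewhere.
> 4. Simultaneously set $y^c_v:=0$ for all pairs $(v,c)$ with $d^c_v>C$.
>
> Colour $G[U]$ greedily with new colours.

**Algorithm 1:** Colouring by clusters.

We will show that the following holds after $j$ rounds, for $0\le j\le I$.

**Invariant.**

(a) If $y^c_v>0$, then $v\in U$, no neighbour of $v$ has colour $c$, $y^c_v\le4e^{2j\tau B}/\Delta$, and $d^c_v\le C$.

(b) Every $v\in U$ has $D_v+C\max(0,1-M_v)\le\theta+j\eta/I$.

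(c) Every $v\in U$ has $Z_v\le e^{-j\tau/4}+j\eta/I$.

Initially $y^c_v\le4/\Delta$, $M_v=1$ and $d^c_v\le\Delta/m\le\theta$. So the invariant holds for $j=0$. Part (a) implies that each $y^c$ is admissible. Together with (2), it also gives $\hat y^c_v\le Y/\Delta$ when $j<I$.

**5.3. Analysis of the algorithm.** In the next three lemmas, we assume that the invariant holds for some $j<I$.

**Lemma 5.3.** *Let $b\in U$ and let $c$ be a colour. The probability that $b$ wins no colour other than $c$ is at most $e^{-\tau(1/4+3\eta)}$.*

*Proof.* By (b), we have $D_b\le\theta+\eta$ and $M_b\ge1-4/C=1-\eta$. The Cauchy–Schwarz inequality and (1) give
$$\sum_{c'}\rho^{c'}_b=\sum_{c'}\frac{y^{c'}_b}{d^{c'}_b+\eta}\ge\frac{M_b^2}{D_b+\eta M_b}\ge\frac{(1-\eta)^2}{\theta+2\eta}\ge\frac14+4\eta.$$
Here we used that $M^2/(D+\eta M)$ is increasing in $M$. Each term of the sum is at most $Y/(\eta\Delta)\le\eta/2$.

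A cluster containing $b$ does not meet $N(b)$. Hence being free for $c'$ is independent of lying in an active cluster of colour $c'$. So $b$ wins $c'$ with probability at least
$$(1-\tau B)\big(1-e^{-\tau\rho^{c'}_b}\big)\ge(1-2\tau B)\,\tau\rho^{c'}_b\ge(1-\eta)\,\tau\rho^{c'}_b.$$
Over $c'\ne c$, these probabilities sum to at least $\tau(1-\eta)(\frac14+\frac72\eta)\ge\tau(\frac14+3\eta)$. Different colours are independent, and the lemma follows. ∎

**Lemma 5.4.** *Every $a\in U$ has $\mathbb E\hat M_a=M_a$, $\ \mathbb E\hat D_a\le D_a$ and $\mathbb E\hat Z_a\le e^{-\tau/4}Z_a$.*

*Proof.* The first claim holds by the definition of $\hat y$. The third follows from Lemma 5.3.

For the second, fix a colour $c$ and drop it from the notation. Let $a$ and $b$ be in the support of $y$. With the product taken over the clusters that meet both $N(a)$ and $N(b)$,
$$\mathbb E[\hat y_a\hat y_b]=\frac{y_ay_b}{\prod_T(1-\tau r_T)}\le\frac{y_ay_b}{1-\tau\kappa(a,b)}\le y_ay_b\big(1+\tau\kappa(a,b)+\tau\eta\big).$$
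The last step uses $\kappa(a,b)\le B$ and $2\tau B^2\le\eta$. By Lemma 4.2(ii),
$$\sum_{b\in N(a)}\mathbb E[\hat y_a\hat y_b]\le y_ad_a\big(1+\tau(\tfrac14+2\eta)\big).$$

If $b\in\hat U$, then $b$ wins no colour other than $c$. This event is independent of $\hat y_a\hat y_b$. By Lemma 5.3, colour $c$ therefore contributes to $\mathbb E\hat D_a$ at most
$$y_ad_a\big(1+\tau(\tfrac14+2\eta)\big)\,e^{-\tau(1/4+3\eta)}\le y_ad_a.$$
Summing over the colours completes the proof. ∎

**Lemma 5.5.** *A good outcome exists, and one can be found in expected polynomial time.*

*Proof.* Fix $a\in U$. We regard all activations of one colour as a single random variable, so there are $m\le\Delta$ independent variables. Each affects $\hat M_a$ by at most $Y/\Delta$. To treat $\hat D_a$ and $\hat Z_a$ we truncate.

Let $X_c$ be the number of neighbours of $a$ that lie in an active cluster of colour $c$. It is at most $t$ times the number of active clusters of colour $c$ that meet $N(a)$. That number is a sum of independent indicators with mean at most $\tau\rho^c(N(a))\le\tau Y/\eta$. Hence $\mathbb EX_c^2=O(1)$.

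Define $\tilde D_a$ and $\tilde Z_a$ like $\hat D_a$ and $\hat Z_a$, but disregard wins in colours with $X_c>\Delta^{1/4}$ when forming $\hat U$. Then $\tilde D_a\ge\hat D_a$ and $\tilde Z_a\ge\hat Z_a$.

One neighbour contributes at most $Y^2/\Delta$ to any of these quantities. So the truncation raises each expectation by at most
$$\frac{Y^2}\Delta\sum_c\frac{\mathbb EX_c^2}{\Delta^{1/4}}=O(\Delta^{-1/4}).$$
This is at most $\xi/2$, since $\Delta\ge K$.

Changing the activations of one colour changes that colour's terms in $\tilde D_a$ by at most $Y^2/\Delta$. It also changes the truncated status of at most $2\Delta^{1/4}$ neighbours. Thus $\tilde D_a$ and $\tilde Z_a$ change by $O(\Delta^{-3/4})$. By McDiarmid's inequality and Lemma 5.4, the probability that (3) fails at $a$ is $\exp(-\Omega(\sqrt\Delta))$.

Now regard the activations of individual clusters as the variables. Failure at $a$ is determined by the clusters that contain a vertex within distance 2 of $a$. Any two vertices of a cluster are within distance 2. Hence the failure events at $a$ and $a'$ share a variable only if $a$ and $a'$ are within distance 6, and each event shares variables with at most $\Delta^7$ others. Since $\Delta\ge K$, the Moser–Tardos theorem applies. ∎

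*Proof of Theorem 5.1.* Consider a round with a good outcome. The colouring stays proper, because a vertex wins $c$ only if it is in the support of $y^c$, and its neighbours are then not free for $c$. This observation, (2) and Step 4 give (a). Part (c) follows from (3).

After Step 3, each $v\in U$ has mass $\hat M_v$ and energy $\hat D_v$. So the left side of (b) has grown by at most $(C+1)\xi=\eta/I$. If Step 4 removes mass $\mu$ from $v$, then it lowers $D_v$ by at least $C\mu$. Hence Step 4 does not increase the left side of (b), and the invariant is preserved.

After $I$ rounds, (c) shows that $G[U]$ has maximum degree at most $(e^{-h/4}+\eta)\Delta\le2\eta\Delta$. The total number of colours is at most
$$m+2\eta\Delta+1\le(\tfrac14+2\epsilon)\Delta.$$
All numbers are rational, and one round increases their lengths at most polynomially. The number of rounds is constant, so the expected running time is polynomial. ∎

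## 6. Hardness of approximation

The constants and symbols in this section are independent of those above.

A *projection game* has two sets of variables and a probability distribution $\mu$ on constraints. A constraint joins a left variable to a right variable, and requires the right label to be a given function of the left label. The *value* of the game is the largest weight of constraints satisfied by one labelling.

**6.1. Games with uniform completeness.** For colouring, a labelling that satisfies most constraints is not enough. As in Feige and Kilian [3], we need a list of labellings that serves every constraint.

Call a system of linear equations over $\mathbb F_2$ *regular* if every equation has exactly three variables, every variable occurs in at most ten equations, and two equations share at most one variable.

**Theorem 6.1** (Minzer and Zheng [12]; see also [13, Section 3])**.** *Let $s<1$ and $\eta>0$. For arbitrarily large $q$, there are an integer $h$ and a polynomial-time map from sufficiently large regular systems to projection games with at most $q$ labels per variable, with the following properties.*

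(i) *If no assignment satisfies more than a fraction $s$ of the equations, then the game has value at most $q^{-(1-\eta)}$.*

(ii) *Each constraint has a list of at most $h$ equations. Every assignment $\sigma$ yields a labelling that satisfies each constraint whose listed equations are all satisfied by $\sigma$.*

Minzer and Zheng state their result as the hardness of a gap problem. Theorem 6.1 records what their reduction does. Its variables are subspaces, $\sigma$ labels them by restriction, and (ii) is their completeness argument before it is averaged over the constraints.

**Lemma 6.2.** *Let $\eta,\delta>0$. For arbitrarily large $q$, there is an integer $R$ such that it is NP-hard to distinguish the following cases for a projection game with at most $q$ labels per variable.*

- *Yes: there are labellings $\lambda_1,\dots,\lambda_R$ such that every constraint is satisfied by at least $(1-\delta)R$ of them.*
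- *No: the value is at most $q^{-(1-\eta)}$.*

*Proof.* We first prove a version for equations, with a small rational parameter $\nu>0$. By the PCP theorem and parallel repetition [16], it is NP-hard to distinguish satisfiable unweighted projection games from those of value less than $4\nu/25$, over a constant alphabet.

We duplicate labels, as in [2]. Replace each label $i$ by the labels $(i,p)$ for $p\in[R]$, and let the projections preserve $p$. This does not increase the value.

Apply Håstad's test. It picks a constraint $(x,x',\pi)$, uniform binary vectors $f$ and $g$ indexed by the labels of $x'$ and $x$, and a noise vector $z$ whose entries are independently 1 with probability $\nu$. It then checks
$$A_{x'}(f)+A_x(g)+A_x(g+f\circ\pi+z)=0$$
on folded tables. If the test accepts with probability $(1+\gamma)/2$, where $\gamma>0$, then the value is at least $4\nu\gamma^2$ [6, Section 5]. So in the No case it accepts with probability at most $3/5$.

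Discard the equations in which, for some $i$, more than $2\nu R$ of the entries $z_{(i,p)}$ equal 1. For large $R$ these have weight at most $1/5$. In the No case, at most a fraction $3/4$ of the remaining weight can be satisfied.

In the Yes case, let $\lambda$ satisfy the original game. For $p\in[R]$, let $\sigma_p$ be the assignment $A_x(g)=g_{(\lambda(x),p)}$. Each remaining equation fails for at most $2\nu R$ values of $p$.

Next we make the system regular. Remove the weights by repeating equations, and give each occurrence of a variable its own copy. Join the copies of each variable by a simple expander of maximum degree at most 8. For each expander edge $uu'$, add the equations
$$u+w_1+w_2=0,\qquad u'+w_3+w_4=0,\qquad w_1+w_3+w_5=0,\qquad w_2+w_4+w_5=0$$
on new variables $w_i$. They can be satisfied exactly when $u=u'$.

Thus each $\sigma_p$ extends to satisfy all the new equations. In the No case, the usual majority decoding shows that at most a fraction $s<1$ of the system can be satisfied, where $s$ is an absolute constant.

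Take $q$ and $h$ from Theorem 6.1 for this $s$, and choose $\nu\le\delta/(2h)$. Each constraint of the resulting game then fails for at most $2\nu hR\le\delta R$ of the labellings. ∎

**6.2. The reduction.** We combine the sampling argument of Lee and Manurangsi [10] with a random version of the shifts of Lund and Yannakakis [11].

**Theorem 6.3.** *Let $\epsilon>0$, and let $k$ be sufficiently large. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no randomized polynomial-time algorithm approximates the chromatic number of $(k+1)$-claw-free graphs within a factor $(\frac14-\epsilon)k$.*

*Proof.* Let $\eta\le\frac16$ be small in terms of $\epsilon$. Let $d=\lfloor k/2\rfloor$, which is large in terms of $\eta$. Take a game from Lemma 6.2 with $\delta=\eta/(2d)$ and with $q^\eta\ge3d/\eta$.

*Sampling.* Let $L$ be a large polynomial in the size of the game. Let $\mu(x)$ be the weight of the constraints at $x$. Make $\lceil\mu(x)L+L^{2/3}\rceil$ copies of each variable $x$. The total number $n$ of copies satisfies $2L\le n\le(2+\eta)L$.

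Draw $M=\lfloor(1-\eta)dL\rfloor$ edges independently. Each edge picks a constraint from $\mu$ and joins uniformly random copies of its two variables. A given copy is an end of the edge with probability at most $1/L$. A given pair of copies is joined with probability at most $L^{-4/3}$.

Delete every edge that has an end of degree greater than $d$, or lies on a cycle of length at most $1/\eta$. Parallel edges count as a cycle. Call the resulting graph $H$.

By the Chernoff bound, an edge has an end of large degree with probability at most $2e^{-\eta^2d/3}$. The expected number of cycles of length $j$ is at most
$$nM^jL^{-(j-1)}L^{-4/3}=O(L^{2/3}).$$
By Markov's inequality, with probability at least $0.95$,
$$|E(H)|\ge(1-3\eta)dL. \tag{4}$$

*The graph $G$.* Fix a proper edge colouring $\mathrm{col}:E(H)\to[2d]$. Let $S_e$ be the set of label pairs that satisfy the constraint of $e$. We identify it with a nonempty subset of $[q]$.

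Let $P\ge(6q^2)^{d/\eta}$ be an integer, and let $\Gamma=\mathbb F_2^{[2d]\times[q]}\times\mathbb Z_P$. For $a\in S_e$, define
$$\phi_e(a)=\big(\mathbf 1_{(\mathrm{col}(e),a)},\ z_{e,a}\big)\in\Gamma,$$
where the $z_{e,a}\in\mathbb Z_P$ are independent and uniform.

The vertex set of $G$ is $E(H)\times\Gamma\times[R]$. The vertices with a given first entry $e$ form a clique. Suppose that $e\ne e'$ share an end $x$. Then $(e,g,p)$ and $(e',g',p')$ are adjacent unless some $a\in S_e$ and $a'\in S_{e'}$ give $x$ the same label and satisfy
$$g-\phi_e(a)=g'-\phi_{e'}(a'). \tag{5}$$
There are no other edges. Every neighbourhood is covered by $2d-1\le k$ cliques, so $G$ is $(k+1)$-claw-free.

**Case Yes.** For $p\in[R]$ and $s\in\Gamma$, the set
$$\{(e,\ s+\phi_e(\lambda_p|_e),\ p)\ :\ \lambda_p\text{ satisfies }e\}$$
is independent. These $R|\Gamma|$ sets cover all but at most $\delta R|\Gamma|$ vertices of the clique of each $e$. The remaining vertices can be coloured greedily with $2d\delta R|\Gamma|$ colours. Hence
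$$\chi(G)\le(1+\eta)R|\Gamma|.$$

**Case No.** We show that each of the following holds with probability at least $1-2^{-n}$.

(A) For every set $W$ of copies, every labelling of $W$ satisfies at most $(1+3\eta)(|W|+\eta n)$ sampled edges inside $W$.

(B) Let $J_1,J_2\subseteq E(H)$ be disjoint, and let $(V(H),J_1)$ have $c$ components. Let $\psi:V(H)\to\mathbb Z_P$ be constant on these components. Suppose that every edge $e=xx'\in J_2$ has distinct $a,a'\in S_e$ with $\psi(x)-\psi(x')=z_{e,a}-z_{e,a'}$. Then $|J_2|\le c+\eta n$.

For (A), fix $W$ and a labelling, and extend it to all copies. Choosing a random copy of each variable gives a random labelling of the game. So a sampled edge is satisfied with probability at most $q^{-(1-\eta)}$.

Let $r=\lceil(1+3\eta)(|W|+\eta n)\rceil\ge\eta L$. The probability that $r$ edges are satisfied is at most
$$\Big(\frac{3M}{r\,q^{1-\eta}}\Big)^r\le q^{-(1-2\eta)r}\le q^{-|W|-\eta n}.$$
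There are $2^n$ sets $W$, each with at most $q^{|W|}$ labellings, and $q^\eta\ge4$. This proves (A).

For (B), there are at most $3^{dn}$ pairs $(J_1,J_2)$, and $P^c$ maps $\psi$ for each pair. For a fixed choice, the condition holds with probability at most $(q^2/P)^{|J_2|}$. So (B) fails with probability at most $(3q^2)^{dn}P^{-\eta n}\le2^{-n}$.

Assume (A) and (B), and consider an independent set of $G$. It has one vertex $(e,g_e,p_e)$ for each $e$ in some set $J\subseteq E(H)$.

Let $x$ be an end of at least two edges of $J$. Each pair of these edges has a witness $(a,a')$ for (5), and the first coordinate of $g_e-g_{e'}$ determines it. For three edges $e,e',e''$ at $x$, add the first coordinates of the three equations (5). The block $\mathrm{col}(e)$ shows that $e$ uses the same element of $S_e$ with $e'$ as with $e''$.

Hence each edge $e\in J$ at $x$ has a well-defined element $a_{e,x}\in S_e$. If $e$ is the only edge of $J$ at $x$, choose $a_{e,x}$ arbitrarily. In both situations, all edges of $J$ at $x$ give the same label $\lambda(x)$ and the same shift
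$$s_x=g_e-\phi_e(a_{e,x}).$$
At copies that meet no edge of $J$, choose $\lambda(x)$ and $s_x$ arbitrarily.

Let $J_1$ consist of the edges $e=xx'\in J$ with $a_{e,x}=a_{e,x'}$, and let $J_2=J\setminus J_1$. Each edge $xx'\in J_1$ is satisfied by $\lambda$ and has $s_x=s_{x'}$. Each edge $e=xx'\in J_2$ has
$$s_x-s_{x'}=\phi_e(a_{e,x'})-\phi_e(a_{e,x}).$$
Applying (B) to the second coordinates of the shifts gives $|J_2|\le c+\eta n$, where $c$ is the number of components of $(V(H),J_1)$.

Let $W$ be the union of the components that contain a cycle. Each of them has more than $1/\eta$ vertices, so at least $c-\eta n$ components are trees. By (A),
$$|J_1|\le\big(n-|W|-c+\eta n\big)+(1+3\eta)(|W|+\eta n)\le n-c+6\eta n.$$
Thus every independent set of $G$ has size at most $(1+7\eta)n$. With (4), this gives
$$\chi(G)\ge\frac{|E(H)|\,R|\Gamma|}{(1+7\eta)n}\ge\frac{(1-3\eta)\,d}{(1+7\eta)(2+\eta)}\,R|\Gamma|$$
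with probability at least $0.9$.

The bounds in the two cases differ by a factor $(1-O(\eta))\,d/2$, which exceeds $(\frac14-\epsilon)k$. ∎

**Remark.** A $(k+1)$-claw-free graph has $\Delta\le k\chi$. So Theorem 6.3 also shows that the coefficient $\frac14$ of $\Delta$ in Corollary 5.2 cannot be lowered, whatever constant multiplies $\chi$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
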